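\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Universality of the parabolic Anderson model\\ with lattice gas interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
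\maketitle

\begin{abstract}
We study the lattice equation $\partial_tu=\Delta u+\sigma(u)\xi$ in dimensions two and three, where $\xi$ is an arbitrary local function of a reversible lattice gas in equilibrium. For every speed-change exclusion process, gradient or not, we prove that the diffusively rescaled and renormalised solutions on the torus converge in law to the continuum generalised parabolic Anderson model driven by an Ornstein--Uhlenbeck process. This was known for the linear equation and the symmetric simple exclusion process, by arguments resting on duality. For Kawasaki dynamics with a mixing Gibbs measure we prove tightness, and show that every limit is the renormalised solution driven by the limit of the potential. The proof combines a multi-time decorrelation estimate on the diffusive scale with a direct renormalisation argument that needs no decay of correlations in time.
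\end{abstract}

\section{Introduction}

This article concerns the generalised parabolic Anderson model
\[
\partial_tu(t,x)=\Delta u(t,x)+\sigma(u(t,x))\,\xi_t(x),
\]
where $x$ ranges over a $d$-dimensional lattice, $\Delta$ is the nearest-neighbour Laplacian and $\xi$ is a random potential evolving in time. We assume that $\sigma$ is either linear, which gives the parabolic Anderson model proper, or smooth and compactly supported. The potential is generated by a conservative particle system. The question is whether the large-scale behaviour of $u$ depends on that system only through its linear fluctuations.

Let $\eps=2^{-N}$, $\Z_N^d=(\Z/2^N\Z)^d$ and $\T^d_N=\eps\Z^d_N$, with $N$ large. Write $\tau_x$ for translations and $\cF_\Lambda$ for the $\sigma$-algebra generated by the occupation variables in $\Lambda$. Fix a local function $U$, put $H=\sum_x\tau_xU$, and let $\mu_N$ be the probability measure on $\{0,1\}^{\Z^d_N}$ proportional to $e^{-H}$. A \emph{lattice gas} is the stationary Markov process $(\eta_t)_{t\in\R}$ with marginal $\mu_N$ and generator
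\[
L=\sum_bL_b,\qquad L_bf(\eta)=c_b(\eta)\,[f(\eta^b)-f(\eta)].
\]
Here $b$ runs over nearest-neighbour bonds, and $\eta^b$ is $\eta$ with the values at the two ends of $b$ exchanged. The rates $c_b$ are strictly positive, translation covariant local functions that do not depend on $N$ and satisfy $c_b(\eta)e^{-H(\eta)}=c_b(\eta^b)e^{-H(\eta^b)}$. We always assume the mixing condition
\begin{equation}\label{e:mix}
\big|\Cov_{\mu_N}(f,g\mid\cF_\Lambda)\big|\le C\,|A|\,|B|\,\|f\|_\infty\|g\|_\infty\,e^{-c\dist(A,B)}
\end{equation}
for $\cF_A$-measurable $f$ and $\cF_B$-measurable $g$, uniformly in $N,\Lambda,A,B$. It holds under Dobrushin's uniqueness condition \cite{Fol82}, hence for the Ising model at high temperature. It also holds when $\mu_N$ is the Bernoulli measure $\nu_\rho$ with $\rho\in(0,1)$, in which case $\eta$ is called a \emph{speed-change exclusion process}.

Given a local function $V$, we set
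\[
\xi^N_t(x)=\eps^{-d/2}\big(\tau_{x/\eps}V(\eta_{t/\eps^2})-\mu_N(V)\big),\qquad x\in\T^d_N .
\]
The linear fluctuations of speed-change exclusion processes were determined by Funaki \cite[Theorem~1]{Fun96}. For $V=\eta(0)$, the field $\xi^N$ converges in law in $D([0,T],\mathcal S'(\T^d))$ to the stationary solution of
\begin{equation}\label{e:OU}
\partial_tY=\dv(D\nabla Y)+\dv\big(\sqrt{2\rho(1-\rho)D}\;\hat\xi\big).
\end{equation}
Here $D=D(\rho)$ is the diffusion matrix, $\hat\xi$ is a vector of space-time white noises, and $Y_0$ is a white noise of variance $\rho(1-\rho)$.

For $d\in\{2,3\}$ the product $\sigma(u)Y$ is ill defined but subcritical in the sense of \cite{Hai14}. One therefore studies
\begin{equation}\label{e:PAM}
\partial_tu^N=\Delta_Nu^N+\sigma(u^N)\,\xi^N-C_N(u^N),\qquad \Delta_N=\eps^{-2}\Delta,
\end{equation}
with a deterministic counterterm $C_N$, which we choose as follows. Put
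\[
\alpha=1-d/4,\qquad K=1/\alpha,
\]
so that $K=2$ if $d=2$ and $K=4$ if $d=3$. For a stationary centred potential $\zeta$ and a real parameter $z$, consider
\begin{equation}\label{e:z}
\partial_tu=\Delta_Nu+z\,\sigma(u)\,\zeta-\sum_{k=2}^Kz^k\,\Gamma_k(u).
\end{equation}
Let $\Phi^k_{[s,t]}(v)$ be the coefficient of $z^k$ in the Taylor expansion at $z=0$ of the solution at time $t$ with value $v$ at time $s$. For a constant function $\theta$, the function $\Gamma_k$ enters $\Phi^k_{[0,1]}(\theta)$ only through the summand $-\Gamma_k(\theta)$. The conditions
\begin{equation}\label{e:norm}
\E\,\Phi^k_{[0,1]}(\theta)=0\qquad(\theta\in\R,\ 2\le k\le K)
\end{equation}
thus determine $\Gamma_2,\dots,\Gamma_K$ recursively. We call $\sum_k\Gamma_k$ the \emph{counterterm of $\zeta$}, and we let $C_N$ be the counterterm of $\xi^N$. By induction, $\Gamma_k$ is a linear combination of products $\sigma^{(n_1)}\cdots\sigma^{(n_k)}$ with $\sum_in_i=k-1$. In particular, for linear $\sigma$ the term $C_N(u)$ is a constant times $u$.

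The same rule applies on $\T^d$. Fix a smooth probability density $\psi$ supported in $(-\frac12,\frac12)^d$ and write $\psi_\delta=\delta^{-d}\psi(\cdot/\delta)$. For a stationary random distribution $X$, let $u^\delta$ solve the continuum version of \eqref{e:PAM} with the spatially mollified potential $\psi_\delta*X$ and its counterterm. If $u^\delta$ converges uniformly in probability as $\delta=2^{-j}\to0$, we call the limit the \emph{renormalised solution driven by $X$}.

For the symmetric simple exclusion process ($c_b\equiv1$), $V=\eta(0)$ and linear $\sigma$, the convergence of $u^N$ was proved by Erhard and Hairer \cite{EH24} in $d=3$ and by Erhard, Hairer and Xu \cite{EHX24} in $d=2$. Related results treat static potentials in $d=2$ \cite{CGP17} and independent walks in $d=1$ \cite{SSSX21}. The proofs in \cite{EH24,EHX24} use regularity structures together with pointwise bounds on space-time cumulants of all orders. These bounds come from duality, which reduces $k$-point functions to the motion of $k$ labelled particles.

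A general lattice gas has no such duality. For non-gradient exclusion processes the sharp decay of the variance of a local function \cite{GY25} and the limit of the quadratic fluctuation field \cite{GZ26} are recent results, and we know of no sharp bounds on higher space-time cumulants. This leaves out of reach the general convergence theorems for singular SPDEs, which assume either cumulant bounds \cite{CH16} or a spectral gap inequality for the law of the noise \cite{HS23}. Our main result is that the scaling limit is nevertheless universal.

\begin{theorem}\label{t:main}
Let $d\in\{2,3\}$, $T>0$, $\beta\in(0,1)$ and $0<\bar\beta<\beta\wedge(2-\frac d2)$. Suppose that the deterministic initial conditions $u^N_0$ are bounded in $\cC^\beta$ and converge uniformly to $u_0$. Let $\eta$ be any speed-change exclusion process and $V$ any local function, and put $v_\rho=\frac{d}{d\rho}\nu_\rho(V)$. Then
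\[
(\xi^N,u^N)\longrightarrow(v_\rho Y,u)\qquad\text{in law},
\]
where $Y$ is given by \eqref{e:OU} and $u$ is the renormalised solution driven by $v_\rho Y$ with initial condition $u_0$. The first component converges as a space-time distribution and the second in $\cC^{\bar\beta}_{\mathfrak s}([0,T]\times\T^d)$.
\end{theorem}

The product form of the invariant measure serves only to identify the limit of $\xi^N$. The nonlinear part of the statement holds for all lattice gases.

\begin{theorem}\label{t:gibbs}
Let $d,T,\beta,\bar\beta,u_0^N$ and $V$ be as above, and let $\eta$ be any lattice gas satisfying \eqref{e:mix}. Then $(\xi^N,u^N)$ is tight. If $\xi^N\to X$ in law along a subsequence, then the renormalised solution $u$ driven by $X$ exists, and $(\xi^N,u^N)\to(X,u)$ in law along that subsequence.
\end{theorem}

In place of cumulant bounds we use a single fact about the dynamics: over a time $t$, correlations spread no further than $\sqrt t$.

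\begin{theorem}\label{t:dec}
Consider a lattice gas in any dimension. Let $A_1,A_2\subset\Z^d_N$ be at distance $R$. For $i=1,2$, let $F_i$ be a finite product of factors $f(\eta_s)$, with $s\in[0,t]$, $|f|\le1$ and $f$ measurable with respect to $\cF_{A_i}$. Then
\[
|\Cov(F_1,F_2)|\le C\exp\Big(-\frac{cR}{\sqrt{1+t}}\Big)+C\,|A_1|\,|A_2|\,e^{-cR},
\]
where $C,c>0$ depend only on the model. The second term can be omitted if $\mu_N=\nu_\rho$.
\end{theorem}

The proof uses the weighted martingale norm that Janvresse, Landim, Quastel and Yau \cite{JLQY99} introduced to study variance decay; see \cite{CCR05} for Gibbs measures. We add a commutator argument that handles many times at once and loses no factor depending on the size of the sets in the first term.

The second ingredient replaces the construction of a model in the sense of \cite{Hai14}. We estimate the coefficients $\Phi^k_I$ on dyadic time intervals and recover the solution by sewing, as Davie \cite{Dav08} and Bailleul \cite{Bai15} do for rough differential equations and Gubinelli and Tindel \cite{GT10} do for evolution equations. As in the renormalisation group arguments of Kupiainen \cite{Kup16} and Duch \cite{Duc21}, each scale is split into its mean and its fluctuation. The fluctuations are controlled by averaging in space alone, which is why Theorem~\ref{t:dec} suffices.

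\begin{remark}
The value $C_N(\theta)$ depends only on $\sigma$ and its derivatives at $\theta$. For an arbitrary smooth $\sigma$, the theorems can therefore be applied to a compactly supported modification, which describes $u^N$ until it leaves a given bounded interval. The proof also gives $\Gamma_k=O(\eps^{2k\alpha-2-\kappa})$ for every $\kappa>0$. For $d=3$ this matches the orders $2^N$, $2^{N/2}$ and $N$ found in \cite{EH24}.
\end{remark}

\begin{remark}
For non-product $\mu_N$ one expects $X$ in Theorem~\ref{t:gibbs} to be an Ornstein--Uhlenbeck process as well. We do not prove this. Nor do we recover the pointwise cumulant bounds of \cite{EH24,EHX24}.
\end{remark}

\subsection{Structure of the article}

Section~\ref{s:proof} derives Theorems~\ref{t:main} and~\ref{t:gibbs} from Theorem~\ref{t:dec} and from an approximation result for general potentials, Theorem~\ref{t:approx}. These two results are proved in Sections~\ref{s:dec} and~\ref{s:flow}, which are independent of each other.

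\subsection{Function spaces and notation}

Distances are taken in the supremum norm. On $\T^d_N$, integrals, the pairing $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_p$ refer to the uniform probability measure, and $\nabla$ is the rescaled discrete gradient. Potentials are extended to $\T^d$ as constants on the cubes of side $\eps$ centred at the lattice points. Solutions and initial conditions are extended by multilinear interpolation. The space $\cC^\beta$ is the usual H\"older space, and $\cC^\beta_{\mathfrak s}$ is the H\"older space for the distance $|t-s|^{1/2}+|x-y|$. We may and do take $T$ to be an integer.

Write $P_t=e^{t\Delta_N}$ and let $p_t$ be its kernel. We use the standard bounds
\begin{equation}\label{e:heat}
\|\nabla^ip_t\|_q\lesssim t^{-\frac i2-\frac d2(1-\frac1q)},\qquad
\int_{|x|\ge R}p_t(x)\,dx\lesssim e^{-R/\sqrt h},
\end{equation}
valid uniformly in $N$ for $1\le q\le\infty$, $0<t\le1$ and $h\ge t\vee\eps^2$.

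\section{Proof of the main results}\label{s:proof}

We first isolate what is needed from the potential.

\begin{assumption}\label{a:noise}
The $\xi^N$ are measurable, locally bounded random functions on $\R\times\T^d_N$ with the following properties, uniformly in $N$.
\begin{enumerate}
\item[(i)] $\xi^N$ is centred and stationary in space and time, and $\E\,\xi^N_t(x)\xi^N_0(0)$ is even in $x$.
\item[(ii)] For every $p<\infty$ one has $\|\langle\xi^N_t,\varphi\rangle\|_{L^p(\Omega)}\le C_p\|\varphi\|_2$.
\item[(iii)] Let $h\in[\eps^2,1]$ and let $t_1,\dots,t_m$ lie in an interval of length $h$. Let each $\varphi_i$ be supported in a ball of radius $\sqrt h$, with $\|\varphi_i\|_2\le1$. If the supports of $\varphi_1,\dots,\varphi_l$ are at distance at least $R$ from those of $\varphi_{l+1},\dots,\varphi_m$, then for every $q>0$
\[
\Big|\Cov\Big(\prod_{i\le l}\langle\xi^N_{t_i},\varphi_i\rangle,\ \prod_{i>l}\langle\xi^N_{t_i},\varphi_i\rangle\Big)\Big|\le C_{m,q}\Big(\frac{\sqrt h}{R}\Big)^q .
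\]
\end{enumerate}
\end{assumption}

Put $\xi^{N,\delta}=\psi_\delta*\xi^N$. Let $u^{N,\delta}$ solve \eqref{e:PAM} with $\xi^N$ and $C_N$ replaced by $\xi^{N,\delta}$ and its counterterm. For $\delta\le\eps$ we have $\xi^{N,\delta}=\xi^N$ on the lattice, so $u^{N,\eps}=u^N$.

\begin{theorem}\label{t:approx}
Let $d,T,\beta,\bar\beta,u^N_0$ be as in Theorem~\ref{t:main} and let Assumption~\ref{a:noise} hold. There is $b>0$ such that
\[
\|u^{N,\delta}\|_{\cC^{\bar\beta}_{\mathfrak s}([0,T]\times\T^d)}\qquad\text{and}\qquad\delta^{-b}\sup_{t\le T}\|u^{N,\delta}_t-u^N_t\|_\infty
\]
are bounded in probability, uniformly in $N$ and $\delta\in\{1,2^{-1},\dots,2^{-N}\}$.
\end{theorem}

\begin{lemma}\label{l:check}
For every lattice gas and every local $V$, Assumption~\ref{a:noise} holds.
\end{lemma}

\begin{proof}
Reversibility and translation invariance give
$\E\,\xi^N_t(x)\xi^N_0(0)=\E\,\xi^N_0(x)\xi^N_t(0)=\E\,\xi^N_0(0)\xi^N_t(-x)$, which proves (i).

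Any $k\ge2$ points with diameter $\ell>0$ split into two groups at distance at least $\ell/k$. By \eqref{e:mix}, all joint moments of $\tau_{x_1}V,\dots,\tau_{x_k}V$ factorise across this splitting up to $O(e^{-c\ell/k})$. Their joint cumulant is therefore $O(e^{-c\ell/k})$. Hence the $k$th cumulant of $\sum_xa_x\tau_xV$ is at most a constant times $\sum_x|a_x|^k\le(\sum_xa_x^2)^{k/2}$. This gives (ii).

In (iii) we may assume, by (ii), that $\lambda=R/\sqrt h$ is large. Truncate each $\langle\xi^N_{t_i},\varphi_i\rangle$ at level $\lambda$. By (ii), this changes the covariance by $O(\lambda^{-q})$ for every $q$. In microscopic units, the two groups depend on sets of size $O((R/\eps)^d)$ at distance at least $R/(2\eps)$, during a time $h/\eps^2\ge1$. Since $R/\eps\ge\lambda$, Theorem~\ref{t:dec} bounds the truncated covariance by $C\lambda^me^{-c\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gibbs}]
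We use only Assumption~\ref{a:noise}. By (ii), $\xi^N$ is tight in a local Sobolev space of negative order. Theorem~\ref{t:approx}, applied with a slightly larger $\bar\beta$, shows that $u^N$ is tight in $\cC^{\bar\beta}_{\mathfrak s}$. It thus suffices to identify the limit in the uniform topology. Suppose that $\xi^N\to X$ in law, and fix $\delta$.

The moment functions $\E\prod_i\xi^{N,\delta}_{t_i}(x_i)$ are bounded uniformly in $N$. By uniform integrability they converge weakly-$*$ to those of $\psi_\delta*X$. The coefficients of the counterterm are polynomials in integrals of these functions against products of heat kernels, see \eqref{e:tree} below, and these products converge in $L^1$. So the counterterm of $\xi^{N,\delta}$ converges to that of $\psi_\delta*X$.

By (ii) and Sobolev embedding, $\int_0^T\|\xi^{N,\delta}_t\|^2_{\cC^1}\,dt$ has bounded expectation. Passing to a further subsequence and a Skorokhod representation, we may assume that almost surely this quantity is bounded and $\xi^N\to X$. Gronwall's lemma then bounds $u^{N,\delta}$, and Duhamel's formula gives $\|u^{N,\delta}_t-P_{t-s}u^{N,\delta}_s\|_\infty\lesssim|t-s|^{1/2}$. By Lemma~\ref{l:holder} below, the $u^{N,\delta}$ are equicontinuous. Every uniform limit point solves the continuum equation with potential $\psi_\delta*X$, since we are multiplying a uniformly convergent sequence by a weakly convergent one. That equation has a unique solution $u^\delta$, again by Gronwall's lemma.

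The argument applies to two values of $\delta$ at once, so that
\[
(\xi^N,u^{N,\delta},u^{N,\delta'})\to(X,u^\delta,u^{\delta'})\qquad\text{in law}.
\]
By Theorem~\ref{t:approx}, $\delta^{-b}\|u^\delta-u^{\delta'}\|_\infty$ is then bounded in probability, uniformly in $\delta'<\delta$. Hence $u^\delta$ converges in probability to a limit $u$. Since $u^{N,\delta}-u^N\to0$ in probability as $\delta\to0$, uniformly in $N$, we conclude that $(\xi^N,u^N)\to(X,u)$ in law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:gibbs}, it remains to show that $\xi^N\to v_\rho Y$. Call a centred local function $g$ \emph{fast} if
\[
\int\chi(t)F(\eta_{t/\eps^2})\,dt\to0\ \text{ in }L^2,\qquad\text{where }F=\eps^{d/2}\sum_x\varphi(\eps x)\,\tau_xg,
\]
for all test functions $\chi$ and $\varphi$. In view of Funaki's theorem, we need that $V-\nu_\rho(V)-v_\rho(\eta(0)-\rho)$ is fast. This is the Boltzmann--Gibbs principle, cf.\ \cite{DPSW86}, and we include a short proof.

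Let first $g(\eta)=f(\eta^b)-f(\eta)$ with $f$ local. Exchanges preserve $\nu_\rho$ and the rates are bounded below. The Cauchy--Schwarz inequality therefore gives $\nu_\rho(FG)^2\lesssim\nu_\rho(G(-L)G)$ for every $G$. Hence the nonnegative function $t\mapsto\nu_\rho(Fe^{tL}F)$ has bounded integral over $\R_+$, the variance in question is $O(\eps^2)$, and $g$ is fast.

Write $\bar\eta_A=\prod_{x\in A}(\eta(x)-\rho)$. If $|A|=|A'|$, then $\bar\eta_A-\bar\eta_{A'}$ is a finite sum of functions of the above form, so it is fast. If $|A|\ge2$, choose sets $A_1,\dots,A_m$ of size $|A|$, no two of which are translates of each other. By orthogonality, the field $F$ of $\frac1m\sum_i\bar\eta_{A_i}$ has variance $O(1/m)$ for large $N$. As $m$ is arbitrary, $\bar\eta_A$ is fast. Finally, $V-\nu_\rho(V)$ is a linear combination of the $\bar\eta_A$ with $A\neq\emptyset$, in which the coefficients of the singletons add up to $v_\rho$.
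\end{proof}

\section{Decorrelation estimate}\label{s:dec}

In this section we work in microscopic units, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(\mu_N)$. For each bond $b$, let $S_b\supset b$ be a set on which $c_b$ depends, with diameter at most a fixed $r_0$. Put $A=A_1\cup A_2$ and
\[
\Lambda_j=\{x:\dist(x,A)\le jr_0\},\qquad j(b)=\min\{j\ge0:S_b\subset\Lambda_j\}.
\]
For $n\ge1$, let $\E'$ refer to the process with generator $L'=\sum_{j(b)\le2n}L_b$ started from $\mu_N$. Each $L_b$ is self-adjoint, so this process is also stationary and reversible.

\begin{proposition}\label{p:cut}
Let $F=\prod_if_i(\eta_{s_i})$ be a finite product, where $s_i\in[0,t]$ and the $f_i$ are $\cF_A$-measurable with $|f_i|\le1$. Then $|\E F-\E'F|\le Ce^{-cn/\sqrt{1+t}}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:dec}]
We may assume $R\ge6r_0$, and we take $n=\lfloor R/(6r_0)\rfloor$. Then $\Lambda_{2n}$ consists of a neighbourhood of $A_1$ and a neighbourhood of $A_2$, at distance at least $R/3$ from each other. Under $\E'$ they evolve independently given $\eta_0$. Applying Proposition~\ref{p:cut} to $F_1$, $F_2$ and $F_1F_2$, we get
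\[
\Cov(F_1,F_2)=\Cov_{\mu_N}(G_1,G_2)+O\big(e^{-cR/\sqrt{1+t}}\big),\qquad G_i=\E'[F_i\mid\eta_0].
\]
The function $G_i$ depends only on the $O(|A_i|R^d)$ sites of the neighbourhood of $A_i$. The claim now follows from \eqref{e:mix}, or from independence if $\mu_N=\nu_\rho$.
\end{proof}

\subsection{A weighted energy estimate}

Let $\cE_b(f,g)=-\langle f,L_bg\rangle$ and $\cE_b(f)=\cE_b(f,f)$, so that $0\le\cE_b(f)\le C\|f\|^2$. Write $E_\Lambda=\mu_N(\,\cdot\mid\cF_\Lambda)$ and $E_j=E_{\Lambda_j}$.

If $S_b\subset\Lambda$, then $L_b$ preserves the $\cF_\Lambda$-measurable functions. Being self-adjoint, it commutes with $E_\Lambda$. If $j\le j(b)-2$, then $S_b$ does not meet $\Lambda_j$. Thus
\begin{equation}\label{e:comm}
L_bE_j=E_jL_b\quad\text{for }j\ge j(b),\qquad L_bE_j=0\quad\text{for }j\le j(b)-2 .
\end{equation}
For the remaining value $j=j(b)-1$ we write
\begin{equation}\label{e:Db}
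E_{j(b)-1}=\hat E_b-D_b,\qquad \hat E_b=E_{\Lambda_{j(b)-1}\cup S_b}.
\end{equation}
Here $\hat E_b$ commutes with $L_b$, and $D_b$ is an orthogonal projection. We set $D_b=0$ if $j(b)=0$. For $\lambda\in(0,\frac14]$, put $w_j=e^{\lambda j}$ and
\[
W=E_0+\sum_{j\ge1}w_j(E_j-E_{j-1}),\qquad\|f\|_W^2=\langle f,Wf\rangle .
\]

\begin{lemma}\label{l:energy}
For every $f$ and every bond $b$,
\[
\sum_{b'}w_{j(b')}\|D_{b'}f\|^2\le C\|f\|_W^2,\qquad
\cE_b(f,Wf)\ge w_{j(b)}\Big(\tfrac12\cE_b(f)-C\lambda^2\|D_bf\|^2\Big).
\]
\end{lemma}

\begin{proof}
Fix $j\ge1$, and let sums run over the bonds with $j(b)=j$. Given $\cF_{\Lambda_{j-1}}$, the function $D_bf$ is centred and depends only on the sites of $S_b\setminus\Lambda_{j-1}$. Every configuration on these sites has conditional probability bounded below. So the conditional supremum of $|D_bf|$ is at most a constant times its conditional $L^2$ norm. By \eqref{e:mix} and Schur's test, $\|\sum D_bf\|^2\le C\sum\|D_bf\|^2$. Since $\Lambda_{j-1}\cup S_b\subset\Lambda_j$,
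\[
\sum\|D_bf\|^2=\Big\langle(E_j-E_{j-1})f,\sum D_bf\Big\rangle\le C\|(E_j-E_{j-1})f\|\Big(\sum\|D_bf\|^2\Big)^{1/2}.
\]
Thus $\sum\|D_bf\|^2\le C\|(E_j-E_{j-1})f\|^2$, and summing over $j$ with weights $w_j$ gives the first bound.

For the second bound put $l=j(b)$. Summation by parts gives
\[
W=w_l+\sum_{j\ge l}(w_{j+1}-w_j)(1-E_j)-\sum_{0\le j<l}(w_{j+1}-w_j)E_j .
\]
By \eqref{e:comm}, the first sum contributes a nonnegative amount to $\cE_b(f,Wf)$, and in the second sum only $j=l-1$ contributes. By \eqref{e:Db},
\[
\cE_b(f,E_{l-1}f)\le\cE_b(f)+C\,\cE_b(f)^{1/2}\|D_bf\|.
\]
We conclude using $w_l-w_{l-1}\le\lambda w_l$ and Young's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{p:cut}}

We may assume that the times $s_i$ are distinct and that $n\ge\sqrt{1+t}$. Take $\lambda=1/(4\sqrt{1+t})$. For $s\in[0,t]$ define
\[
a_s=\E\Big[\prod_{s_i\le s}f_i(\eta_{s_i})\Bigm|\eta_s=\cdot\Big],\qquad
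v_s=\E'\Big[\prod_{s_i>s}f_i(\eta_{s_i})\Bigm|\eta_s=\cdot\Big].
\]
Between the times $s_i$ we have $\partial_sa=La$, by reversibility, and $\partial_sv=-L'v$. At these times, $a_{s_i}=f_ia_{s_i-}$ and $v_{s_i-}=f_iv_{s_i}$.

Multiplication by $f_i$ commutes with every $E_j$, so it does not increase $\|\cdot\|_W$. Between the jumps, Lemma~\ref{l:energy} gives
\[
\partial_s\|a_s\|_W^2\le-\sum_bw_{j(b)}\cE_b(a_s)+C\lambda^2\|a_s\|_W^2 .
\]
The same holds for $v$ in reversed time, with the sum restricted to $j(b)\le2n$. Since $\|a_0\|_W\le1$, $v_t=1$ and $\lambda^2t\le1$, we obtain
\begin{equation}\label{e:en}
\sup_{s\le t}\big(\|a_s\|_W^2+\|v_s\|_W^2\big)+\int_0^te(s)\,ds\le C,\qquad
e(s)=\sum_{j(b)\le2n}w_{j(b)}\big(\cE_b(a_s)+\cE_b(v_s)\big).
\end{equation}

Now let $\Pi=\frac1n\sum_{j=n}^{2n-1}E_j$ and $G(s)=\langle a_s,\Pi v_s\rangle$. Since $\Pi$ commutes with the $f_i$, the function $G$ is continuous. Moreover $G(0)=\E'F$ and $G(t)=\E F$. By \eqref{e:comm}, $L_b\Pi=0$ whenever $j(b)>2n$. Using \eqref{e:comm} again and then \eqref{e:Db}, we find
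\begin{align*}
G'(s)&=\sum_{j(b)\le2n}\big[\cE_b(\Pi a_s,v_s)-\cE_b(a_s,\Pi v_s)\big]\\
&=\frac1n\sum_{n<j(b)\le2n}\big[\cE_b(a_s,D_bv_s)-\cE_b(D_ba_s,v_s)\big].
\end{align*}
All bonds in the last sum have $w_{j(b)}\ge e^{\lambda n}$. The Cauchy--Schwarz inequality and the first bound of Lemma~\ref{l:energy} yield
\[
|G'(s)|\le Cn^{-1}e^{-\lambda n}\,e(s)^{1/2}\big(\|a_s\|_W+\|v_s\|_W\big).
\]
By \eqref{e:en}, $|G(t)-G(0)|\le Cn^{-1}\sqrt t\,e^{-\lambda n}\le Ce^{-\lambda n}$. \qed

\section{Estimates on the flow}\label{s:flow}

We now prove Theorem~\ref{t:approx}. Assumption~\ref{a:noise} is in force, $\delta\in\{1,2^{-1},\dots,2^{-N}\}$, and we write $\xi^\delta$ for $\xi^{N,\delta}$.

Fix $M\ge2$ and let $\cB$ be the set of functions $v$ on $\T^d_N$ with $\|v\|_\infty\le M$. For a smooth map $\Psi$ from $\cB$ to functions on $\T^d_N$, set
\[
\|\Psi\|_{(m)}=\max_{0\le i\le m}\ \sup_{v\in\cB}\|D^i\Psi(v)\| ,
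\]
where the norms of multilinear maps are those induced by $\|\cdot\|_\infty$. A dyadic interval is one of the form $I=[j2^{-n},(j+1)2^{-n}]$ with $n\ge0$. Its left and right halves are denoted by $I_-$ and $I_+$.

For a random variable $Z$ and a deterministic $B$ we write $Z\prec B$ if
\[
\|Z\|_{L^p(\Omega)}\le C_{p,\kappa}\,\delta^{-\kappa}B\qquad\text{for all }p<\infty,\ \kappa>0,
\]
uniformly in $N$, $\delta$ and all space and time variables. We call $Z$ \emph{negligible} if $Z\prec\delta^q$ for every $q$. We can afford to lose small powers of $\delta$ because we compare only consecutive mollification scales.

\begin{proposition}\label{p:coef}
Let $\Phi$ and $\tilde\Phi$ be the Taylor coefficients of \eqref{e:z} for $\zeta=\xi^\delta$ and $\zeta=\xi^{\delta/2}$, each normalised by \eqref{e:norm}. Put $a=1/8$. For $1\le k\le K$, every $m$ and every dyadic $I$,
\[
\|\Phi^k_I\|_{(m)}+\|\tilde\Phi^k_I\|_{(m)}\prec|I|^{k\alpha},\qquad
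\|\Phi^k_I-\tilde\Phi^k_I\|_{(m)}\prec|I|^{k\alpha}\Big(1\wedge\frac{\delta^2}{|I|}\Big)^a .
\]
\end{proposition}

The flow property of \eqref{e:z} gives an identity that we use twice. Write $P=P_{|I|/2}$. Since $\Phi^0_{I_\pm}=P$ is linear, comparing powers of $z$ shows that for $k\ge1$
\begin{equation}\label{e:chen}
\Phi^k_I(v)-P\Phi^k_{I_-}(v)-\Phi^k_{I_+}(Pv)=\sum\frac1{i!}\,D^i\Phi^j_{I_+}(Pv)\big[\Phi^{k_1}_{I_-}(v),\dots,\Phi^{k_i}_{I_-}(v)\big].
\end{equation}
The sum runs over $i,j,k_1,\dots,k_i\ge1$ with $j+k_1+\dots+k_i=k$.

\subsection{Proof of Theorem~\ref{t:approx}}

We first show how the theorem follows from Proposition~\ref{p:coef}. Choose $\gamma<\alpha$ with $\vartheta:=(K+1)\gamma>1$ and $2\gamma>\bar\beta$. Set
\[
\tn\Phi=\max_{1\le k\le K}\ \sup_I\,|I|^{-k\gamma}\|\Phi^k_I\|_{(K+1)},
\]
where $I$ ranges over the dyadic subintervals of $[0,T]$. The next two lemmas are deterministic.

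\begin{lemma}\label{l:sew}
Let $u,\tilde u$ solve two equations of the form \eqref{e:z} with $z=1$ and bounded potentials, and suppose that their coefficients satisfy $\tn\Phi,\tn{\tilde\Phi}\le\Lambda$. There are $h_0,C>0$, depending only on $\Lambda$, $\gamma$ and $K$, with the following property. If $|u|,|\tilde u|\le M-1$ on a dyadic interval $I_0\subset[0,T]$ of length at most $h_0$, then for $s<t$ in $I_0$
\[
\|u_t-P_{t-s}u_s\|_\infty\le C|t-s|^\gamma,\qquad
\|(u-\tilde u)_t-P_{t-s}(u-\tilde u)_s\|_\infty\le Cw\,|t-s|^\gamma,
\]
where $w=\tn{\Phi-\tilde\Phi}+\sup_{r\in I_0}\|u_r-\tilde u_r\|_\infty$.
\end{lemma}

\begin{proof}
Let $I=[s,t]\subset I_0$ be dyadic, with length $h$ and midpoint $r$. Put $Q_I=\sum_{k=0}^K\Phi^k_I$ and $S_I=Q_{I_+}\circ Q_{I_-}-Q_I$. For small $h_0$, the map $Q_{I_-}$ sends the ball of radius $M-1$ into $\cB$.

For $j\ge1$, expand $\Phi^j_{I_+}(Q_{I_-}v)$ around $P_{h/2}v$ to order $K-j$, with integral remainder. By \eqref{e:chen}, all terms of total order at most $K$ cancel in $S_I$. The other terms have total order at least $K+1$ and contain at most $K$ derivatives of $\Phi^j_{I_+}$. Hence, on the ball of radius $M-1$, both $S_I$ and $DS_I$ are $O(h^\vartheta)$, and $S_I-\tilde S_I=O(wh^\vartheta)$.

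The remainder $R_I=u_t-Q_I(u_s)$ satisfies
\begin{equation}\label{e:R}
R_I=R_{I_+}+\int_0^1DQ_{I_+}(u_r-\lambda R_{I_-})\,R_{I_-}\,d\lambda+S_I(u_s).
\end{equation}
Let $x(h)$ and $y(h)$ be the largest values of $\|R_I\|_\infty/h$ and $\|R_I-\tilde R_I\|_\infty/h$ over dyadic $I\subset I_0$ of length $h$. For the fixed lattice and potential, $u_t$ and $Q_I(u_s)$ both agree with the first Picard iterate up to $O(h^2)$. So $x(h)$ and $y(h)$ tend to zero with $h$.

Since $\|DQ_{I_+}\|\le1+Ch^\gamma$, identity \eqref{e:R} gives
\[
x(h)\le(1+Ch^\gamma)\,x(h/2)+Ch^{\vartheta-1}.
\]
Iterating, we get $x(h)\le Ch^{\vartheta-1}$. Now subtract the two versions of \eqref{e:R}. We have $\|D^2Q_{I_+}\|\le Ch^\gamma$ and $\|DQ_{I_+}-D\tilde Q_{I_+}\|\le Cwh^\gamma$. Together with the bound on $x$, this gives
\[
y(h)\le(1+Ch^\gamma)\,y(h/2)+Cwh^{\vartheta-1},
\]
whence $y(h)\le Cwh^{\vartheta-1}$.

As $u_t-P_hu_s=R_I+\sum_{k\ge1}\Phi^k_I(u_s)$, both claims hold for dyadic intervals. An arbitrary interval $(s,t)$ is a union of dyadic intervals, at most two of each length. The general case follows because $P$ is a contraction and the solutions are continuous in time.
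\end{proof}

\begin{lemma}\label{l:holder}
If $\|u_0\|_{\cC^\beta}\le\Lambda$ and $\|u_t-P_{t-s}u_s\|_\infty\le\Lambda|t-s|^\gamma$ on $[0,T]$, then the norm of $u$ in $\cC^{\beta\wedge2\gamma}_{\mathfrak s}$ is $O(\Lambda)$, uniformly in $N$.
\end{lemma}

\begin{proof}
With $h_j=2^{-j}t$ we have
\[
u_t-P_tu_0=\sum_{j\ge1}P_{h_j}\big(u_{t-h_j}-P_{h_j}u_{t-2h_j}\big).
\]
The $j$th term is $O(\Lambda h_j^\gamma)$ and its gradient is $O(\Lambda h_j^{\gamma-1/2})$. Since $\gamma<\frac12$, the sum is bounded in $\cC^{2\gamma}$. Regularity in time then follows from the hypothesis and the bound $\|(P_h-1)f\|_\infty\lesssim h^{\beta'/2}\|f\|_{\cC^{\beta'}}$, with $\beta'=\beta\wedge2\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:approx}]
Let $b=\frac12\min(a,\alpha-\gamma)$. By Proposition~\ref{p:coef},
\[
|I|^{-k\gamma}\|\Phi^k_I-\tilde\Phi^k_I\|_{(K+1)}\prec|I|^b\delta^{2b}.
\]
Summing $p$th moments over all dyadic $I\subset[0,T]$, with $p>1/b$, gives $\E\tn{\Phi-\tilde\Phi}\lesssim\delta^b$. In the same way, $\E\tn\Phi\lesssim1$ for $\delta=1$. Write $\Phi[\delta]$ for the coefficients belonging to $\xi^\delta$. Summing over scales, we obtain
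\begin{equation}\label{e:model}
\E\tn{\Phi[\delta]}\lesssim1,\qquad\E\tn{\Phi[\delta]-\Phi[\eps]}\lesssim\delta^b .
\end{equation}
We may therefore work on the event that $\tn{\Phi[\delta]}$ and $\tn{\Phi[\eps]}$ are at most a large constant $\Lambda$.

Suppose that $\sigma$ has compact support. The counterterms vanish outside this support, so all large constants solve the equation. The comparison principle then bounds the solutions by a deterministic $M-1$.

Suppose instead that $\sigma$ is linear, and take $M=2$. Apply the first bound of Lemma~\ref{l:sew} to a solution divided by its supremum over $I_0$. If $C|I_0|^\gamma\le\frac12$, this shows that the supremum norm at most doubles across $I_0$. So the solutions are bounded on $[0,T]$ in terms of $\Lambda$, and by linearity we may divide them by this bound.

In both cases Lemma~\ref{l:sew} applies on all short dyadic intervals. With Lemma~\ref{l:holder}, it gives the H\"older bound. If $I_0$ starts at $s$ and $C|I_0|^\gamma\le\frac12$, it also gives
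\[
\sup_{t\in I_0}\|u^{N,\delta}_t-u^N_t\|_\infty\le2\|u^{N,\delta}_s-u^N_s\|_\infty+\tn{\Phi[\delta]-\Phi[\eps]} .
\]
We iterate this over $[0,T]$ and use \eqref{e:model}.
\end{proof}

It remains to prove Proposition~\ref{p:coef}.

\subsection{The first coefficient}

For a function $F$ on $\T^d_N$ and $r\in(0,1]$, put $[F]_r=r^{-1}\int_0^r\|P_sF\|_\infty\,ds$.

\begin{lemma}\label{l:tools}
\begin{enumerate}
\item[(a)] If $F(x)\prec B$ and $\nabla F(x)\prec\delta^{-C}B$, then $\|F\|_\infty\prec B$.
\item[(b)] If $t\ge r$ and $\|\nabla^ig\|_\infty\lesssim r^{-i/2}$ for $i=0,1,2$, then $\|P_t(gF)\|_\infty\lesssim[F]_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Morrey's inequality on cubes of side $\ell=\delta^C$ to the multilinear interpolation of $F$. It gives $\|F\|_\infty\lesssim\ell^{-d/p}(\|F\|_p+\ell\|\nabla F\|_p)$ for $p>d$. Take $p$th moments, with $p$ large.

For (b), the identity $F=P_rF-\int_0^r\Delta_NP_sF\,ds$ and the bound $\|P_rF\|_\infty\le[F]_r$ give
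\[
|\langle\varphi,F\rangle|\le\big(\|\varphi\|_1+r\|\Delta_N\varphi\|_1\big)[F]_r .
\]
Take $\varphi=p_t(x-\cdot)g$, and use \eqref{e:heat} and the discrete Leibniz rule.
\end{proof}

On the lattice, $\xi^\delta$ is the convolution of $\xi^N$ with a probability kernel $\bar\psi_\delta$ supported in the ball of radius $\delta$. This kernel satisfies $\|\bar\psi_\delta\|_2\lesssim\delta^{-d/2}$ and $\|\nabla\bar\psi_\delta\|_\infty\lesssim\delta^{-d-1}$, and so does $\bar\psi_{\delta/2}$. By \eqref{e:heat},
\[
\|(\bar\psi_\delta-\bar\psi_{\delta/2})*p_s\|_2\lesssim s^{-d/4}\big(1\wedge\delta/\sqrt s\big)\le s^{-d/4}(\delta^2/s)^a .
\]
Note that $d/4+a<1$. Assumption~\ref{a:noise}(ii) and Lemma~\ref{l:tools}(a) thus give, for $\zeta\in\{\xi^\delta,\xi^{\delta/2}\}$,
\begin{equation}\label{e:xi}
\|\zeta_t\|_\infty\prec\delta^{-d/2},\qquad[\zeta_t]_r\prec r^{-d/4},\qquad[\xi^\delta_t-\xi^{\delta/2}_t]_r\prec r^{-d/4}(\delta^2/r)^a .
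\end{equation}

Now $\Phi^1_{[0,t]}(v)=\int_0^tP_{t-s}\big(\sigma(P_sv)\,\xi^\delta_s\big)\,ds$. In its derivatives, $\sigma(P_sv)$ is replaced by $\sigma^{(i)}(P_sv)\prod_{l\le i}P_sv_l$ with $\|v_l\|_\infty\le1$. These functions satisfy the hypothesis of Lemma~\ref{l:tools}(b) with $r=s\wedge(t-s)$. Hence
\[
\|\Phi^1_{[0,t]}\|_{(m)}\lesssim\int_0^t[\xi^\delta_s]_{s\wedge(t-s)}\,ds\prec t^\alpha .
\]
The same argument applies to $\tilde\Phi^1$ and to the difference. By stationarity, this proves Proposition~\ref{p:coef} for $k=1$.

\subsection{Averaging in space}

Let $J=[s,s+h]$. A \emph{tree integral on $J$} maps a function $v\colon\T^d_N\to\R^q$ to the function
\begin{equation}\label{e:tree}
x_0\longmapsto\int_{\mathcal D}dr\int dx_1\cdots dx_n\ \prod_{i=1}^np_{r_{\pi(i)}-r_i}(x_{\pi(i)}-x_i)\;\zeta^i_{r_i}(x_i)\;f_i\big(P_{r_i-s}v(x_i)\big).
\end{equation}
Here $r_0=s+h$, $\pi(1)=0$, and $1\le\pi(i)<i$ for $i\ge2$. The domain $\mathcal D$ is a measurable set of $(r_1,\dots,r_n)\in J^n$ with $r_i<r_{\pi(i)}$. Each $\zeta^i$ is one of $1,\xi^\delta,\xi^{\delta/2}$, and the $f_i$ are smooth.

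A \emph{local map on $J$} is a linear combination of tree integrals on $J$ with deterministic coefficients of size $O(\delta^{-C})$. It is understood that the number of terms and of vertices is bounded, and that the $f_i$ come from a fixed finite list. The law of a local map is translation invariant. So, for a constant $\theta$, the mean $\bar\Theta(\theta):=\E\,\Theta(\theta)(x)$ does not depend on $x$.

Iterating Duhamel's formula for \eqref{e:z} writes $\Phi^k_J$ as a combination of integrals of the form \eqref{e:tree}. A vertex either has order $1$ and carries $\zeta$ times a derivative of $\sigma$, or has order $j\ge2$ and carries a derivative of $\Gamma_j$. The orders add up to $k$. By \eqref{e:xi} and induction, the coefficients of the products $\sigma^{(n_1)}\cdots\sigma^{(n_j)}$ in $\Gamma_j$ are $O(\delta^{-C})$. Hence $\Phi^k_J$ is a local map on $J$. So is the left side of \eqref{e:chen} for $I=J$, because its second and third terms are obtained from $\Phi^k_J$ by restricting all times to $J_-$ or to $J_+$.

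The next lemma says that, seen from a longer time interval, a local map acts like the deterministic reaction term $\bar\Theta/h$.

\begin{lemma}\label{l:avg}
Let $J=[s,s+h]\subset[0,t]\subset[0,1]$ with $h\ge\delta^2$, and put $s'=t-s-h$ and $r=s\wedge s'$. Let $\Theta$ be a local map on $J$ such that $\|\Theta\|_{(m)}\prec B$ for all $m$, where $B\ge\delta^C$. Then, for all $m$,
\[
\Big\|P_{s'}\Theta(P_s\,\cdot)-\frac1h\int_JP_{t-\ell}\,\bar\Theta(P_\ell\,\cdot)\,d\ell\Big\|_{(m)}\prec B\Big(\frac h{h+r}\Big)^\omega
\]
with $\omega=1/2$. If $\E\Theta$ commutes with the reflection $v\mapsto v(-\,\cdot)$, one can take $\omega=d/4$.
\end{lemma}

\begin{proof}
The map $(v,v_1,\dots,v_i)\mapsto D^i\Theta(v)[v_1,\dots,v_i]$ is a local map with vector-valued input, and it satisfies the same hypotheses. Differentiating the expression in the lemma produces the same expression for this map. It therefore suffices to treat $m=0$, for inputs $v$ with values in $[-M,M]^q$.

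Fix $\kappa>0$ and put $R=\delta^{-\kappa}\sqrt h$. If $R>\sqrt r/4$, we bound each of the two terms by $B$, which gives the claim up to a factor $\delta^{-2\kappa}$. Assume now that $R\le\sqrt r/4$. We prove the bound $B(R^2/r)^\omega$, which suffices because $\kappa$ is arbitrary. All estimates below are uniform in $v$.

\smallskip\noindent\emph{Step 1: expansion in the input.}
Let $w=P_sv$, so that $\|\nabla^iw\|_\infty\lesssim r^{-i/2}$. For a site $x$, let $w^x$ equal $w$ on the ball of radius $R$ about $x$ and equal the constant $w(x)$ elsewhere. The $f_i$ are Lipschitz on $[-M,M]^q$. By the tail bound in \eqref{e:heat}, replacing $w$ by $w^x$ changes the value at $x$ of a tree integral by at most
\[
Ce^{-\delta^{-\kappa}}\prod_i\int_J\|\zeta^i_\ell\|_\infty\,d\ell,
\]
which is negligible.

Put $\lambda^x_j(y)=R^{-1}(y-x)_j\mathbf 1_{|y-x|\le R}$. Then $\|w^x-w(x)\|_\infty\lesssim R/\sqrt r$, and
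\[
w^x-w(x)=\sum_{j=1}^d\lambda^x_j\,R\nabla_jw(x)+O(R^2/r).
\]
Taylor's formula gives, up to a negligible error that is uniform in $x$,
\begin{equation}\label{e:taylor}
\Theta(w)(x)=A_0(w(x),x)+\sum_{j=1}^dA_j(w(x),x)\cdot R\nabla_jw(x)+O\big(\|\Theta\|_{(2)}R^2/r\big).
\end{equation}
Here $A_0(\theta,x)=\Theta(\theta)(x)$, and $A_j(\theta,x)\cdot e=D\Theta(\theta)[\lambda^x_je](x)$ for $e\in\R^q$. These fields are stationary in $x$ and bounded by a constant times $\|\Theta\|_{(1)}$.

By \eqref{e:tree}, their components, as functions of $\theta$, lie in a fixed finite-dimensional space of smooth functions on $[-M,M]^q$. So there are finitely many fixed points $\theta_l$ and smooth functions $g_l$ such that
\begin{equation}\label{e:interp}
A_j(\theta,x)=\sum_lg_l(\theta)\,A_j(\theta_l,x),\qquad 0\le j\le d.
\end{equation}

\smallskip\noindent\emph{Step 2: fluctuations.}
Let $A$ be a component of $A_j(\theta_l,\cdot)-\E A_j(\theta_l,\cdot)$, so that $\|A\|_\infty\prec B$. We claim that
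\begin{equation}\label{e:clt}
\|P_\ell A\|_\infty\prec B\,(R^2/\ell)^{d/4},\qquad0<\ell\le1 .
\end{equation}
This is clear for $\ell\le R^2$, so let $\ell>R^2$. Let $y_1,\dots,y_{2p}$ be independent points with density $p_\ell(x-\cdot)$. Then $\E(P_\ell A(x))^{2p}$ is the average over these points of $\E\prod_iA(y_i)$, and the latter is always $\prec B^{2p}$.

By \eqref{e:tree} and \eqref{e:heat}, $A(y)$ is, up to a negligible error, a constant plus an integral of products of values of $\xi^\delta$ and $\xi^{\delta/2}$ at times in $J$ and at sites within distance $R$ of $y$. The integration is against a deterministic signed measure of total mass $O(\delta^{-C})$. Suppose that some $y_i$ is at distance more than $4R$ from all the other points. Since $\sqrt h/R=\delta^\kappa$ and $\E A(y_i)=0$, Assumption~\ref{a:noise}(iii) shows that $\E\prod_iA(y_i)$ is negligible.

Otherwise, the graph joining points at distance at most $4R$ has no isolated vertex. It then has at most $p$ components and contains a forest with $p$ edges. The probability of this event is
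\[
O\big((R^d\|p_\ell\|_\infty)^p\big)=O\big((R^2/\ell)^{dp/2}\big).
\]
Therefore $P_\ell A(x)\prec B(R^2/\ell)^{d/4}$. Since $\nabla P_\ell A(x)\prec B/\delta$, Lemma~\ref{l:tools}(a) gives \eqref{e:clt}.

As $d<4$, it follows that $[A]_r\prec B(R^2/r)^{d/4}$. The functions $g_l(w)$ and $g_l(w)R\nabla_jw$ satisfy the hypothesis of Lemma~\ref{l:tools}(b). By \eqref{e:interp}, after applying $P_{s'}$ to \eqref{e:taylor} we may replace every $A_j$ by its expectation, at a cost $\prec B(R^2/r)^{d/4}$.

\smallskip\noindent\emph{Step 3: expectations.}
The terms $\E A_j$ with $j\ge1$ contribute $\prec BR/\sqrt r$. If $\E\Theta$ commutes with the reflection, they vanish, because $D\E\Theta(\theta)$ is then a convolution with an even kernel while $\lambda^x_j$ is odd about $x$.

The term $\E A_0$ contributes $P_{s'}\bar\Theta(P_sv)$. For $\ell\in J$, the operators $P_\ell-P_s$ and $P_{t-\ell}-P_{s'}$ have norm $O(h/r)$ on bounded functions, by \eqref{e:heat}. So this contribution differs from $P_{t-\ell}\bar\Theta(P_\ell v)$ by a term $\prec Bh/r$. Since $\frac12\le\frac d4<1$, all errors are of the required size.
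\end{proof}

\subsection{Proof of Proposition~\ref{p:coef}}

Let $2\le k\le K$, and assume the proposition for all smaller $k$ and all $m$. We treat the three bounds together. Let $\Xi_J$ stand for $\Phi^k_J$, for $\tilde\Phi^k_J$ or for their difference. For dyadic $h\in[\delta^2,1]$, put $B_h=h^{k\alpha}$ in the first two cases and $B_h=h^{k\alpha}(\delta^2/h)^a$ in the third. For a dyadic interval $J$ of length $h>\delta^2$, define the local map
\[
\Theta_J=\Xi_J-P_{h/2}\,\Xi_{J_-}-\Xi_{J_+}(P_{h/2}\,\cdot).
\]
The right side of \eqref{e:chen} contains only coefficients of order less than $k$. The induction hypothesis and H\"older's inequality therefore give
\begin{equation}\label{e:theta}
\|\Theta_J\|_{(m)}\prec B_h\qquad\text{for all }m.
\end{equation}

\smallskip\noindent\emph{Step 1: means.}
By stationarity, $\bar\Xi_J$ and $\bar\Theta_J$ depend only on $h=|J|$. We denote them by $\bar\Xi_h$ and $\bar\Theta_h$. For $h>\delta^2$ they satisfy
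\begin{equation}\label{e:mean}
\frac{\bar\Xi_h}h=\frac{\bar\Xi_{h/2}}{h/2}+\frac{\bar\Theta_h}h .
\end{equation}
The normalisation \eqref{e:norm} says that $\bar\Xi_1=0$. Hence $\bar\Xi_h/h=-\sum_{h<h'\le1}\bar\Theta_{h'}/h'$, the sum being over dyadic $h'$. This sum has $O(\log(2/\delta))$ terms, and $B_{h'}/h'$ is nonincreasing in $h'$ because $k\alpha\le1$. Thus
\begin{equation}\label{e:mbound}
\|\bar\Xi_h\|_{\cC^m[-M,M]}\prec B_h,\qquad\delta^2\le h\le1 .
\end{equation}

\smallskip\noindent\emph{Step 2: short intervals.}
We prove, as part of the induction, that
\begin{equation}\label{e:gamma}
\|\Gamma_k\|_{\cC^m[-M,M]}\prec\delta^{2k\alpha-2}.
\end{equation}
Let $t\le\delta^2$. The map
\[
v\longmapsto\Phi^k_{[0,t]}(v)+\int_0^tP_{t-\ell}\,\Gamma_k(P_\ell v)\,d\ell
\]
is a combination of tree integrals whose vertices all have order less than $k$. We bound these using only that heat kernels have mass one. By \eqref{e:xi}, a vertex of order $1$ contributes a factor $\prec t\delta^{-d/2}=t\delta^{2\alpha-2}$. By \eqref{e:gamma}, a vertex of order $2\le j<k$ contributes a factor $\prec t\delta^{2j\alpha-2}$. Since $t\delta^{2j\alpha-2}\le t^{j\alpha}$ for $1\le j\le K$, the displayed map has norm $\prec t^{k\alpha}$.

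Take $t=\delta^2$ and constant $v$, and take expectations. Comparing with \eqref{e:mbound} gives \eqref{e:gamma} at order $k$. Consequently $\|\Phi^k_{[0,t]}\|_{(m)}\prec t^{k\alpha}$ for all $t\le\delta^2$. The same argument applies to $\tilde\Phi^k$, and the bound on the difference follows from the triangle inequality. This proves the proposition for $|I|\le\delta^2$.

\smallskip\noindent\emph{Step 3: long intervals.}
For $|J|=\delta^2$ put $\Theta_J=\Xi_J$. By Step~2, \eqref{e:theta} holds for these intervals too. Let $I=[0,t]$ be dyadic with $t>\delta^2$. Iterating the definition of $\Theta_J$ gives
\[
\Xi_I=\sum_{\delta^2\le h\le t}\ \sum_{J=[s,s+h]\subset I}P_{t-s-h}\,\Theta_J(P_s\,\cdot),
\]
where $h$ and $J$ are dyadic. We apply Lemma~\ref{l:avg} to each term. By \eqref{e:mean}, $\sum_h\bar\Theta_h/h=\bar\Xi_t/t$. The main terms therefore add up to
\[
\frac1t\int_0^tP_{t-\ell}\,\bar\Xi_t(P_\ell\,\cdot)\,d\ell,
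\]
whose norm is $\prec B_t$ by \eqref{e:mbound}. The errors add up to
\begin{equation}\label{e:err}
\prec\sum_{\delta^2\le h\le t}B_h\sum_{n=1}^{t/h}n^{-\omega}\lesssim\sum_{\delta^2\le h\le t}B_h\Big(\frac th\Big)^{1-\omega}.
\end{equation}

If $k=2$, then $\E\Theta_J$ is built from heat kernels and from the covariances of $\xi^\delta$ and of $\xi^{\delta/2}$. These are even in space by Assumption~\ref{a:noise}(i). So we may take $\omega=d/4$, and then $k\alpha+\omega-1=\alpha\ge\frac14$. If $k\ge3$, then $d=3$, and $\omega=\frac12$ already gives $k\alpha+\omega-1\ge\frac14$.

In both cases $k\alpha-a>1-\omega$. The sum \eqref{e:err} is thus dominated by its term $h=t$, which is $B_t$. Hence $\|\Xi_I\|_{(m)}\prec B_t$, and by stationarity the same holds for every dyadic interval of length $t$. This completes the induction. \qed

\end{document}
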